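\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\def\pf{\noindent\textbf{Proof -- }}
\def\qed{\hfill$\blacksquare$\medskip}
\def\R{\mathbb R}\def\Z{\mathbb Z}\def\EE{\mathbb E}
\def\g{\mathfrak g}\def\h{\mathfrak h}
\def\A{\mathcal A}\def\B{\mathcal B}\def\D{\mathcal D}\def\En{\mathcal E}
\def\HH{\mathcal H}\def\J{\mathcal J}\def\LL{\mathcal L}\def\M{\mathcal M}
\def\N{\mathcal N}\def\PP{\mathcal P}\def\U{\mathcal U}\def\X{\mathcal X}
\def\Q{\mathsf Q}\def\I{\mathsf I}\def\hh{\mathsf h}
\def\dd{\mathrm d}\def\Hol{\mathrm{Hol}}\def\Ad{\mathrm{Ad}}
\def\bG{\overline G}\def\eps{\varepsilon}

\title{Large deviations for the lattice Yang-Mills measure\\ in three and four dimensions}
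\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the Yang-Mills energy is the rate function for the large deviations of Wilson's lattice gauge theory on the torus of dimension three or four, as the coupling constant $T$ and the mesh $1/n$ tend to zero together. In dimension three, no relation between $T$ and $n$ is needed. In dimension four, we assume only that $T\log n\to0$. The structure group is any compact, connected, simply connected Lie group. We deduce the asymptotic free energy of a 't~Hooft twist.
\end{abstract}

\section*{Introduction}

Quantum Yang-Mills theory asks for a random connection whose density, with respect to a non-existent Lebesgue measure, would be proportional to $\exp(-S(\omega)/2T)$. Here $S$ is the Yang-Mills energy and $T>0$ is the coupling constant. One testable meaning of this prescription is that, for small $T$, the random field should resemble a given connection $\omega$ with probability about $e^{-S(\omega)/2T}$. Instanton calculations rest on this belief. L\'evy and Norris \cite{LN} made it a theorem on compact surfaces, in the form of a large deviation principle. Their proof starts from explicit marginals which exist only in dimension two. The later semiclassical results of \cite{DN} and \cite{BCCKM} are also two-dimensional.

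In dimension $d=3$ or $4$, the starting point is Wilson's measure \cite{Wilson} on a lattice of mesh $1/n$. Laplace's method applies to it as long as $1/T$ is much larger than the number $n^d$ of degrees of freedom. Beyond this point the energy of a typical field diverges, and the question is whether the short-distance fluctuations change the price of a macroscopic field. The fundamental work on these fluctuations is that of Balaban \cite{Bal3,Bal4,Bal5}, who constructed effective actions and proved ultraviolet stability. Chatterjee \cite{Ch} determined the logarithm of the partition function up to $o(n^d)$. A construction of a four-dimensional continuum limit has recently been announced by OpenAI, as reported in \cite{BCHZ}. Our proofs use none of these theorems, and we know of no earlier large deviation principle of this kind for a non-abelian theory above dimension two.

In this paper we prove that principle on the tori of dimension three and four. We observe the lattice field through its block averages, at a resolution which may tend to zero as slowly as one wishes. The theorem says that their holonomies satisfy a large deviation principle. The rate function is $\frac12S$ on the holonomies of $H^1$ connections, on bundles of any instanton number, and is infinite elsewhere. In dimension three the mesh may tend to zero arbitrarily fast, so the principle passes to every continuum limit point. In dimension four we require $T\log n\to0$. We also allow twisted boundary conditions, and this gives consequences in which no averaging appears. For $SU(2)$ in dimension four, for instance, the ratio of a doubly twisted partition function to the periodic one is $\exp(-(2\pi^2+o(1))/T)$, the weight of half an instanton.

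Asymptotic freedom predicts that the fluctuations replace $1/T$ by $1/T-b_0\log n$ in dimension four, with $b_0>0$. The condition $T\log n\to0$ should therefore be necessary for the rate function to be $\frac12S$. We do not prove this, and we do not treat the regime in which $T\log n$ has a positive limit.

There are five sections. The first defines the measures and the rate functions and states the results. The second explains how the energy is read off from the holonomy. The third derives the theorems from two technical propositions, which are proved in the fourth and the fifth. An appendix deals with the linear theory.

The first of these propositions constructs effective actions for fields of small curvature. The framework is Balaban's: block averages, tree gauges, linear minimizers and analytic bounds \cite{Bal1,Bal2,Bal4}; see also Federbush \cite{Fed}. In place of cluster expansions, we compute each fluctuation integral with a Langevin equation, in the spirit of \cite{PW}, which we solve by a contraction argument. The second proposition removes the large fields. These cannot be neglected, because in dimension four a defect of any size costs only $O(1/T)$. We show that when the group is simply connected, any plaquette which is not small lies in a cube of bounded size in which almost all the energy can be removed. This estimate is a gauge-theoretic relative of the universal energy bound of Hardt, Kinderlehrer and Lin \cite{HKL}. Its proof refines a gauge scale by scale, as in \cite{Chev}.

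\section{The large deviation principle}

\subsection{The lattice measures}

Let $d\in\{3,4\}$ and $M=\R^d/\Z^d$. Let $G$ be a compact, connected, simply connected group of unitary matrices. Its Lie algebra $\g$ is semisimple, and $\pi_2(G)=0$. Matrices carry the Hilbert-Schmidt norm and $\Z^d$ the supremum norm. We write $\Lambda_r=[-r,r]^d$. Fix a subgroup $\Pi$ of the centre of $G$, put $\bG=G/\Pi$, and fix a {\it twist} $z=(z_{ij})_{i<j}$ with $z_{ij}\in\Pi$. Periodic boundary conditions correspond to $z=1$, and in that case one may take $\Pi=\{1\}$.

A {\it field} $U$ assigns to each oriented link $xy$ of $\Z^d$ an element $U_{xy}=U_{yx}^{-1}$ of $G$. The holonomy $U(\gamma)$ is the ordered product along a path $\gamma$, and $U_p$ is the holonomy round a plaquette $p$. Gauge transformations and translations act by $U^g_{xy}=g(x)U_{xy}g(y)^{-1}$ and $(\tau_xU)_e=U_{e+x}$.

Following 't~Hooft \cite{tH1}, let $\U_n$ be the set of fields such that $\tau_{ne_j}U=U^{c_j}$ for all $j$, where $c_j(x)=\prod_{i<j}z_{ij}^{\lfloor x_i/n\rfloor}$. It is a product of $dn^d$ copies of $G$, and $dU$ denotes its Haar probability measure. The plaquettes of such a field are periodic, and we regard them as living on the torus $(\Z/n\Z)^d$. Let $E_X(U)$ be the sum of $|U_p-1|^2$ over the plaquettes of a region $X$, and let $E(U)$ be the sum over the torus. Wilson's measure is
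$$dP_{T,n,z}(U)=\frac1{Z_{T,n,z}}\exp\Big(-\frac{n^{4-d}}{2T}E(U)\Big)\,dU.$$
We write $\U_n(\delta)$ for the set of $U\in\U_n$ such that $|U_p-1|<\delta$ for all $p$.

\subsection{Block averages}

The {\it axial path} from $y$ to $x$ adjusts the coordinates one after another. Fix an integer $L$. Block $y$ is the set $Ly+\{0,\ldots,L-1\}^d$. For $x$ in this block, let $\gamma_x$ be the axial path from $Ly$ to $x$. Let $\pi$ be the nearest-point projection from matrices onto $G$, which is real-analytic near $G$. Set
$$(\B U)_{y,y+e_i}=\pi\Big(L^{-d}\sum_{x\in\text{block }y}U(\gamma_x)\,U([x,x+Le_i])\,U(\gamma_{x+Le_i})^{-1}\Big).$$
If the nearest point is not unique, use $U([Ly,Ly+Le_i])$ instead. This is a variant of Balaban's average \cite{Bal2}. It satisfies $\B(U^g)=(\B U)^{g(L\,\cdot)}$, and so maps $\U_{Ln}$ to $\U_n$.

\subsection{The rate functions}

The pull-back to $\R^d$ of a smooth principal $\bG$-bundle over $M$ is trivial. The unit translations act on it by $\bG$-valued functions, whose lifts $g_j$ to $G$ satisfy
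$$g_j(x+e_i)g_i(x)=z'_{ij}\,g_i(x+e_j)g_j(x)$$
for some twist $z'$. This twist is the obstruction class of the bundle in $H^2(M,\Pi)$. Let $\A_z$ be the set of all $H^1$ connections on all bundles of class $z$. The Yang-Mills energy of $\omega\in\A_z$, with curvature $F$, is
$$S(\omega)=\sum_{i<j}\int_M|F_{ij}|^2\,dx.$$
If $\omega$ is smooth, its holonomies along the links of $m^{-1}\Z^d$ define, after a gauge transformation, a field $V^\omega_m\in\U_m$. One has $m^{4-d}E(V^\omega_m)\to S(\omega)$ as $m\to\infty$.

Let $\mathbb L$ be the countable set of loops on $M$, based at $0$, which consist of finitely many segments parallel to the axes with rational endpoints. Let $\X$ be the space of probability measures on $M\times(\bG^{\mathbb L}/\Ad)$, where $\Ad$ denotes simultaneous conjugation. With the weak topology, $\X$ is compact and metrizable.

By Fubini's theorem, a connection $\omega\in\A_z$ has a holonomy $h(x+l)$ along $x+l$ for almost every $x$ and every $l\in\mathbb L$. Its {\it holonomy distribution} $\Hol(\omega)\in\X$ is the law of $(x,(h(x+l))_{l\in\mathbb L})$ when $x$ is uniform on $M$. For $V\in\U_m$ we define $\Hol(V)\in\X$ in the same way, after projecting $V$ to $\bG$ and turning $x+l$ into a lattice loop by the map $x\mapsto\lfloor mx\rfloor$.

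\begin{definition}[Rate functions]
For $f\in\X$, set $I_z(f)=\frac12S(\omega)$ if $f=\Hol(\omega)$ for some $\omega\in\A_z$, and $I_z(f)=+\infty$ otherwise.
\end{definition}

We shall see that $I_z$ is well defined and lower semi-continuous. Note that $\min I_1=0$.

\subsection{Statement of the main results}

We call a sequence of parameters $(T,n,m,K)$ {\it admissible} if $n=mL^K$ and
$$T\to0,\qquad m\to\infty,\qquad Tm^d\log m\to0,\qquad\text{and, if }d=4,\quad T\log n\to0.$$
The integer $m$ plays no part in the measure. It only fixes the resolution $1/m$ at which the field is observed. In the following statements $L$ is any integer larger than a constant depending on $G$, and limits are taken along an admissible sequence.

\begin{theorem}[Large deviations]\label{thm:ldp}
The laws of $\Hol(\B^KU)$ under $P_{T,n,z}$ satisfy a large deviation principle on $\X$ with rate function $I=I_z-\min I_z$. That is, for $O$ open and $F$ closed in $\X$,
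\begin{align*}
\liminf T\log P_{T,n,z}\big(\Hol(\B^KU)\in O\big)&\ge-\inf_OI,\\
\limsup T\log P_{T,n,z}\big(\Hol(\B^KU)\in F\big)&\le-\inf_FI.
\end{align*}
\end{theorem}

\begin{theorem}[Free energy of a twist]\label{thm:free}
$$\lim T\log\frac{Z_{T,n,z}}{Z_{T,n,1}}=-\frac12\min_{\omega\in\A_z}S(\omega).$$
\end{theorem}

Since $m$ can be chosen to grow slowly, Theorem \ref{thm:free} applies whenever $T\to0$ and $n\to\infty$ along powers of $L$, with $T\log n\to0$ if $d=4$.

Let us take $d=4$ and $G=SU(2)$, and write $g^2=2T$ as physicists do. A self-dual connection of charge $q$ has energy $8\pi^2|q|$, so Theorem \ref{thm:ldp} gives it the weight $e^{-8\pi^2|q|/g^2}$. Now let $z_{12}=z_{34}=-1$, the other $z_{ij}$ being $1$. Then every charge lies in $\frac12+\Z$, and $\mathrm{diag}(i\pi,-i\pi)(x_1dx_2+x_3dx_4)$ is self-dual with energy $4\pi^2$, see \cite{tH2}. Hence the limit in Theorem \ref{thm:free} is $-2\pi^2$.

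In dimension three, we may remove the lattice first. Fix $T$ and let $n=L^i$ tend to infinity. By compactness, the joint laws of the fields $V_j=\B^{i-j}U$ have limit points on $\prod_j\U_{L^j}$.

\begin{corollary}[Continuum limit]
Let $d=3$. For each $T$, let $P_T$ be any such limit point. If $T\to0$, $j\to\infty$ and $TjL^{3j}\to0$, then the laws of $\Hol(V_j)$ under $P_T$ satisfy the large deviation principle of Theorem \ref{thm:ldp}.
\end{corollary}

\pf For each $T$, choose $n$ such that the laws of $\Hol(V_j)$ under $P_T$ and $P_{T,n,z}$ are within Prokhorov distance $e^{-1/T^2}$. The resulting sequence is admissible, and the two families are exponentially equivalent. \qed

Throughout the proofs, $C$ and $c$ are positive constants which depend only on $G$ and $d$. Any further dependence is shown by subscripts.

\section{Holonomy distributions and the energy}

\subsection{Connections}

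We use the following form of Uhlenbeck's compactness theorem.

\begin{theorem}[Compactness theorem]\label{thm:U}
Let $(\omega_i)$ be a sequence of smooth connections in $\A_z$ with bounded energy. There exist a subsequence, a finite set $M_0\subset M$ and a connection $\omega\in\A_z$ with the following property. The set $M\setminus M_0$ is covered by balls on which, in suitable $H^2$ gauges, the connection forms converge weakly in $H^1$, and the transition functions weakly in $W^{1,4}$, to those of $\omega$.
\end{theorem}

For $d=3$ this is in \cite{U1}, and $M_0$ is empty. For $d=4$, the convergence off $M_0$ and the persistence of the obstruction class are due to Sedlacek \cite{Sed}, and the extension across $M_0$ to Uhlenbeck \cite{U2}; see also \cite{Riv}. That an $H^1$ connection on an $H^2$ bundle is $H^2$-equivalent to one on a smooth bundle is proved in \cite{Sil}.

In this situation $\Hol(\omega_i)\to\Hol(\omega)$. Indeed, by the theorems of Rellich and Fubini, we may pass to a further subsequence along which, for almost every $x$, the forms converge in $L^2$ along each piece of $x+l$ and the transition functions converge at the junctions. The same argument shows that $\Hol$ is continuous for the $H^1$ topology on a fixed bundle. So is $S$, because $H^1\subset L^4$. Thus every $\omega\in\A_z$ can be approximated by smooth connections, with convergence of both $\Hol$ and $S$.

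For $h\in\bG$, let $\varrho(h)$ be the least value of $|\tilde h-1|$ over the lifts $\tilde h$ of $h$. For rational $s\in(0,1)$, let $l^{ij}_s$ be the boundary of the square of side $s$ in the $(i,j)$ plane. Define a continuous function on $\X$ by
$$S_s(f)=s^{-4}\sum_{i<j}\int\varrho\big(h(l^{ij}_s)\big)^2\,df.$$

\begin{lemma}\label{lem:energy}
For every $\omega\in\A_z$, one has $S(\omega)=\sup_sS_s(\Hol(\omega))$. The function $I_z$ is well defined and lower semi-continuous.
\end{lemma}

\pf For smooth $\omega$, the energy inequality of Sengupta \cite{Sen,LN} bounds $\varrho(h(x+l_s^{ij}))^2$ by $s^2$ times the integral of $|F_{ij}|^2$ over the square. Integrating over $x$ gives $S_s\le S$. This extends to $\A_z$ by approximation.

Conversely, write $\omega$ locally as a form $A\in H^1$, and let $h_s(x)\in G$ be its holonomy round the square at $x$. Then $h_s-1$ differs from the sum of the first two iterated integrals of $A$ by at most $C(\oint|A|)^3$, which is $O(s^3)$ in $L^1_{loc}$. Divided by $s^2$, these two integrals converge in $L^1_{loc}$ to $\partial_iA_j-\partial_jA_i$ and $[A_i,A_j]$, by Stokes' formula and the continuity of translations in $L^2$. Fatou's lemma gives $\liminf_{s\to0}S_s\ge S$.

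The last assertion follows from the first and from Theorem \ref{thm:U}. \qed

\subsection{Lattice fields}

\begin{proposition}\label{prop:liminf}
Let $\delta$ be small enough. Suppose that $V_m\in\U_m(\delta)$ and $\Hol(V_m)\to f$ along a sequence $m\to\infty$. Then $\liminf\frac12m^{4-d}E(V_m)\ge I_z(f)$.
\end{proposition}

\pf We may assume that $m^{4-d}E(V_m)$ has a finite limit. We first interpolate $V=V_m$ by a smooth connection, as was first done by L\"uscher \cite{Lu}. We work in lattice units. Let $\varphi_a=\varphi(\cdot-a)$, $a\in\Z^d$, be a smooth partition of unity with $\varphi$ supported in $(-1,1)^d$. For nearby sites $a$ and $b$, let $V_{ab}=V_{ba}^{-1}$ be the holonomy along a shortest path, chosen in a translation-invariant way. Let $\eps_a$ be the maximum of $|V_p-1|$ within distance $10$ of $a$.

For $x\in\R^d$, let $P_x$ be the set of families $(h_a)_{|a-x|<3}$ in $G$ such that each $h_a$ is within a small fixed distance of each $V_{ab}h_b$, and
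$$h_a=\pi\Big(\sum_b\varphi_b(x)V_{ab}h_b\Big).$$
Choose $a_0$ with $\varphi_{a_0}\ge c$ near $x$, and a local gauge in which $V_{ab}=1+O(\eps_{a_0})$. Set $h_{a_0}=1$. The linearization of the equations indexed by $a\ne a_0$ is a strict contraction. They therefore have a unique solution near $1$, which is smooth in $x$ and equal to $1+O(\eps_{a_0})$ in $C^2$. Where $\varphi_a>0$, the $a$-th equation says that $\sum\varphi_a\varphi_b\,\mathrm{Re\,tr}(h_a^*V_{ab}h_b)$ is critical in $h_a$. This function is invariant under simultaneous right multiplication, so the equation indexed by $a_0$ follows from the others.

Hence the sets $P_x$ form a principal $G$-bundle over $\R^d$, trivialized near $a$ by $h_a$. Its transition functions are $h_ah_b^{-1}=V_{ab}+O(\eps_a)$ in $C^2$. Give it the connection $\sum_a\varphi_ah_a^{-1}dh_a$. The construction commutes with gauge transformations and translations, so after rescaling we obtain a smooth $\omega_m\in\A_z$ with $S(\omega_m)\le Cm^{4-d}E(V)$. The holonomies of $\omega_m$ and $V$ along $x+l$ differ by at most $C\sum\eps_a$, summed along the loop. The mean of this over $x$ is at most $C_lm^{1-d/2}E(V)^{1/2}=O(1/m)$. Thus $\Hol(\omega_m)\to f$, and Theorem \ref{thm:U} shows that $f=\Hol(\omega)$ for some $\omega\in\A_z$.

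Finally, if $\gamma$ bounds a lattice rectangle $X$ with sides at most $\lceil sm\rceil$, then $|V(\gamma)-1|^2\le\lceil sm\rceil^2E_X(V)$. A given $(i,j)$ plaquette lies in the rectangle associated with $x+l_s^{ij}$ with probability $s^2m^{2-d}$. Hence $S_s(f)\le\lim m^{4-d}E(V_m)$ for every $s$, and Lemma \ref{lem:energy} concludes the proof. \qed

\section{Large deviations for the block averages}

\subsection{Two technical results}

Set $n_k=n/L^k$ and $\beta_k=n_k^{4-d}/T$ for $0\le k\le K$. Define a local energy by
$$E^*_x(U)=\sum_{p\subset\Z^d}e^{-\frac12\sqrt{|p-x|}}\,|U_p-1|^2.$$

\begin{proposition}[Effective actions]\label{prop:eff}
Let $L$ be large enough, then $\eta>0$ small enough, then $\delta>0$ small enough. There exists $\theta\in(0,\delta/2)$ such that the following holds, far enough along any admissible sequence. There are gauge-invariant functions $w_0,\ldots,w_K$ of the fields with $\sup_p|U_p-1|<\delta$, with the properties below. We write $W_k(U)=\sum_xw_k(\tau_xU)$, the sum being over the torus of side $n_k$, and $d\lambda_k=e^{-\beta_kW_k}dU$ on $\U_{n_k}(\delta)$.

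1. One has $W_0=\frac12E$. There are numbers $\mathsf z_k>0$ independent of $z$, and $\eps_k\ge0$ with $T\sum_k\eps_k\to0$, such that for every measurable $\varphi\ge0$,
$$e^{-\eps_k}\int_{\U_{n_k}(\theta)}\varphi\circ\B\,d\lambda_k\le\mathsf z_k\int\varphi\,d\lambda_{k+1}\le e^{\eps_k}\int_{\U_{n_k}(\delta)}\varphi\circ\B\,d\lambda_k.$$

2. If $U=U'$ on $\Lambda_r$, then $|w_k(U)-w_k(U')|\le Ce^{-\sqrt r}$. On $\U_{n_k}(\delta/2)$, the derivative of $W_k$ with respect to any one link is bounded by $C$.

3. One has $|w_k|\le CE_0^*$. If a set $X$ of sites of the torus contains all sites within distance $2$ of a set $Y$ of plaquettes, then
$$\sum_{x\in X}w_k(\tau_xU)\ge\tfrac12E_Y(U)-C\eta\sum_{x\in X}E^*_x(U).$$
In particular, $W_k\ge(\frac12-C\eta)E$.

4. For smooth $\omega\in\A_z$, $\limsup m^{4-d}W_K(V^\omega_m)\le(\frac12+C\eta)S(\omega)$.
\end{proposition}

We extend $W_0=\frac12E$ and $\lambda_0$ to the whole of $\U_n$, so that $\lambda_0=Z_{T,n,z}P_{T,n,z}$.

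\begin{proposition}[Removal of large fields]\label{prop:repair}
In the same situation, there exist $\gamma,C'>0$, depending only on $G,d,L,\eta,\delta$, with the following property. For each $k$ there are an integer-valued function $N$ and a random map $\PP$ with values in $\U_{n_k}(\theta)$, both defined on $\U_{n_k}(\delta)$, and on $\U_n$ if $k=0$. The fields $U$ and $\PP U$ differ on at most $C'N(U)$ links, and for every measurable $\varphi\ge0$,
$$\int e^{\gamma\beta_kN(U)}\,\EE\varphi(\PP U)\,d\lambda_k(U)\le\big(1-C'n_k^de^{-\gamma\beta_k}\big)^{-1}\int_{\U_{n_k}(\theta)}\varphi\,d\lambda_k.$$
\end{proposition}

We postpone the proofs to Sections \ref{sec:eff} and \ref{sec:repair}, and deduce the theorems. Put $\mathsf Z=\prod_{k<K}\mathsf z_k$. Admissibility implies that, for every $a>0$,
\begin{equation}\label{eq:adm}
\sum_k\beta_k^{-1}\to0,\qquad\sum_k\beta_k^2n_k^{2d}e^{-a\beta_k}\to0,\qquad T\sum_k\beta_kn_k^de^{-a\sqrt{n_k}}\to0.
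\end{equation}

\subsection{The lower bound}

Let $O\subset\X$ be open and let $\omega\in\A_z$ be smooth, with $\Hol(\omega)\in O$. Consider the fields $V\in\U_m$ whose links are all within $m^{-5}$ of those of $V^\omega_m$. They form a set of Haar measure at least $e^{-Cm^d\log m}=e^{-o(1/T)}$. For large $m$ they satisfy $\Hol(V)\in O$. By parts 2 and 4 of Proposition \ref{prop:eff}, they also satisfy $m^{4-d}W_K(V)\le(\frac12+C\eta)S(\omega)+o(1)$. We iterate the right-hand inequality of part 1 and use the density of smooth connections. This gives
\begin{equation}\label{eq:lower}
\liminf T\log\big[\mathsf Z^{-1}\lambda_0\big(\Hol(\B^KU)\in O\big)\big]\ge-(1+C\eta)\inf_OI_z.
\end{equation}

\subsection{The upper bound (Exponential approximation)}

Starting from $U$, distributed according to $\lambda_0$, set $\tilde U_0=\PP U$ and $\tilde U_{k+1}=\PP\B\tilde U_k$. Let $\hat\lambda$ be the joint distribution of these fields, and let $\hat N$ be the sum of the $K+1$ values of $N$ which occur. Apply Proposition \ref{prop:repair} and the left-hand inequality of Proposition \ref{prop:eff}.1 alternately. Since $\beta_k\ge1/T$, we find
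\begin{equation}\label{eq:chain}
\int e^{\gamma\hat N/T}\varphi(\tilde U_K)\,d\hat\lambda\le\mathsf Z\,e^{o(1/T)}\int_{\U_m(\theta)}\varphi(V)\,e^{-(\frac12-C\eta)m^{4-d}E(V)/T}\,dV.
\end{equation}
In particular, $\hat\lambda(\hat N>N_0)\le\mathsf Ze^{-(\gamma N_0+o(1))/T}$ for every $N_0$.

A link of $\B^jU$ depends only on the links of $U$ in the union of two adjacent blocks of side $L^j$. Changing one link at any level therefore changes at most $2d$ links at level $K$. So, if $\hat N\le N_0$, the fields $\B^KU$ and $\tilde U_K$ differ on at most $2dC'N_0$ links. The loop $x+l$ visits a given link with probability $O(m^{1-d})$. Hence, on this event, the distance between $\Hol(\B^KU)$ and $\Hol(\tilde U_K)$ tends to zero uniformly.

Let $F\subset\X$ be closed and let $F'$ be a closed neighbourhood of $F$. By Proposition \ref{prop:liminf} and the compactness of $\X$,
$$\liminf_m\ \inf\big\{\tfrac12m^{4-d}E(V):V\in\U_m(\theta),\ \Hol(V)\in F'\big\}\ge\inf_{F'}I_z.$$
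Take for $\varphi$ in (\ref{eq:chain}) the indicator of $\{\Hol(V)\in F'\}$. Then let $N_0\to\infty$ and let $F'$ decrease to $F$. Since $I_z$ is lower semi-continuous, we obtain
\begin{equation}\label{eq:upper}
\limsup T\log\big[\mathsf Z^{-1}\lambda_0\big(\Hol(\B^KU)\in F\big)\big]\le-(1-C\eta)\inf_FI_z.
\end{equation}

\noindent\textbf{Proof of Theorems \ref{thm:ldp} and \ref{thm:free} -- }With $z=1$ and $O=F=\X$, the bounds (\ref{eq:lower}) and (\ref{eq:upper}) give $T\log(Z_{T,n,1}/\mathsf Z)\to0$. As $\mathsf Z$ does not depend on $z$, we may replace it in both bounds by $Z_{T,n,1}$, and then let $\eta\to0$. The case $O=F=\X$ is Theorem \ref{thm:free}, and Theorem \ref{thm:ldp} follows by normalization. \qed

\section{The effective actions}\label{sec:eff}

In this section we prove Proposition \ref{prop:eff}. The parameters are chosen in the order $L,\eta,\delta$, and $\beta_k$ is then taken large. All estimates are uniform in $k$. The symbol $o(\delta)$ refers to $\delta\to0$ with $L$ fixed, and $C_\delta$ may depend on $L$, $\eta$ and $\delta$.

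\subsection{Local functions}

Let $\D_\delta$ be the set of complex fields given on positively oriented links by $U_e=e^{iY_e}U'_e$, where $Y_e\in\g$, $\sup|Y_e|<\delta$, and the {\it real part} $U'$ is a field with $\sup|U'_p-1|<\delta$. This set is open for the uniform topology. It contains $e^ZU$ whenever $U\in\D_{\delta/2}$ and $Z$ is $\g_{\mathbb C}$-valued with $\sup|Z_e|<c\delta$. For $U\in\D_\delta$ and a loop $\gamma$ of length $r$,
\begin{equation}\label{eq:loop}
|U(\gamma)-1|\le C\delta r^2e^{C\delta r}.
\end{equation}

Let $u$ be holomorphic on $\D_\delta$. For $a>0$, let $\|u\|_a$ be the least constant such that $|u|\le\|u\|_a$ and
$$|u(U)-u(\tilde U)|\le\|u\|_a\,e^{-a\sqrt r}\quad\text{whenever }U=\tilde U\text{ on }\Lambda_r.$$
We call $u$ a {\it local function} if $\|u\|_1<\infty$, if it is real on real fields, and if it is invariant under real gauge transformations. By holomorphy, it is then constant along any path $t\mapsto U^{\exp(t\chi)}$ which stays in $\D_\delta$, where $\chi$ is bounded and $\g_{\mathbb C}$-valued. For $a<b$, it follows from the definition that
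\begin{equation}\label{eq:interp}
\|u\|_a\le2\,(\sup|u|)^{1-a/b}\,\|u\|_b^{a/b}.
\end{equation}

Let $u^{(j)}$ be the term of degree $j$ in the Taylor series of $A\mapsto u(e^A)$. By Cauchy's estimate its kernel decays like $e^{-\sqrt r}$, so it is defined on $1$-cochains $A$ of polynomial growth. Since $\g$ has no invariant vector, $u^{(1)}=0$. It follows that $u^{(2)}(A)$ depends only on the coboundary $\dd A$. For a constant $2$-cochain $\Phi$, let $A^\Phi$ be its primitive which vanishes on the axial paths from $0$. We define the {\it marginal part} of $u$ to be the quadratic form
$$\mu(u)(\Phi)=u^{(2)}(A^\Phi).\qquad\text{It satisfies }|\mu(u)|\le C\delta^{-2}\|u\|_1.$$

\begin{lemma}\label{lem:vanish}
Let $j\le3$, and let $u$ be a local function on $\D_\delta$ whose Taylor terms of degree less than $j$ vanish. Then $|u|\le C\|u\|_1(\delta'/\delta)^j$ on $\D_{\delta'}$ for $\delta'\le\delta$. For real $U$,
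$$|u(U)|\le C\delta^{-j}\|u\|_1\sum_pe^{-\frac12\sqrt{|p|}}|U_p-1|^j.$$
\end{lemma}

\pf Put the real part of $U$ in the {\it axial gauge}, where it is trivial on the axial paths from $0$. Let $a_r$ be the maximum of $|U_e-1|$ on $\Lambda_r$. Then $a_r\le Cr\delta'$ if $U\in\D_{\delta'}$, and $a_r\le Cr\max_{p\subset\Lambda_r}|U_p-1|$ if $U$ is real. Let $U^r$ be equal to $U$ on $\Lambda_r$ and to $1$ elsewhere. While $a_{r+1}<c\delta$, Schwarz's lemma gives
$$|u(U^{r+1})-u(U^r)|\le C\|u\|_1e^{-\sqrt r}(a_{r+1}/\delta)^j.$$
At the first $r$ with $a_{r+1}\ge c\delta$, the same bound holds for $u(U)-u(U^r)$ by locality. It remains to sum over $r$. \qed

We use the same notions, and the same lemma, for functions of a field together with variables $\zeta_y$ attached to the sites, and for gauge-covariant vector-valued functions.

\subsection{The reference actions}

For an integer $\ell\ge1$ and a cochain $A$ on $\Z^d$, let $\Q_\ell A$ be the cochain whose value on a unit cell $\sigma$ is the mean, over $x\in\{0,\ldots,\ell-1\}^d$, of the sum of $A$ over $x+\ell\sigma$. Then $\Q_\ell$ commutes with $\dd$, and $\Q_{\ell L}=\Q_L\Q_\ell$. For $2$-cochains, Jensen's inequality gives
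\begin{equation}\label{eq:jensen}
|\Q_\ell F(P)|^2\le\ell^{4-d}\sum_p\vartheta(P,p)|F(p)|^2,\qquad\vartheta\ge0,\quad\sum_P\vartheta(P,p)=1,
\end{equation}
where $\vartheta$ is $\ell^{d-2}$ times the kernel of $\Q_\ell$. The next result is a version of the linear theory of \cite{Bal1}. We prove it in the appendix.

\begin{proposition}\label{prop:linear}
There are linear maps $\HH_\ell$ on $1$-cochains of polynomial growth, given by real kernels which are covariant under block translations, such that $\Q_\ell\HH_\ell=1$ and the following properties hold.

1. The cochain $\dd\HH_\ell B$ is the only closed $F$ of polynomial growth which satisfies $\Q_\ell F=\dd B$ and is orthogonal to every closed, exponentially decaying $F'$ with $\Q_\ell F'=0$. If $\dd B$ is constant, it equals $\ell^{-2}\dd B$.

2. If $B$ is the indicator of a link at the origin and $F=\dd\HH_\ell B$, then for $0<|x-x'|\le\ell$,
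$$\ell|\HH_\ell B(x)|+\ell^2|F(x)|+\ell^{5/2}\frac{|F(x)-F(x')|}{|x-x'|^{1/2}}\le Ce^{-c|x|/\ell}.$$
\end{proposition}

From now on $\ell=L^k$ and $\M=\Q_\ell\HH_{\ell L}$. By part 1,
\begin{equation}\label{eq:semi}
\Q_L\M=1,\qquad\dd\HH_\ell\M=\dd\HH_{\ell L},\qquad\dd\M A^\Phi=L^{-2}\Phi.
\end{equation}
The bounds of part 2 hold for $\M$, with $L$ in place of $\ell$.

For a site $y$ and a link $e$, let $h$ be the holonomy of $U$ along the loop formed by $e$ and the axial paths from $y$ to its endpoints. Let $A^y(U)_e$ be the orthogonal projection of $\frac12(h-h^{-1})$ on $\g_{\mathbb C}$. To first order, $A^y(e^B)$ differs from $B$ by a coboundary. With $\langle X,Y\rangle=-\mathrm{tr}(XY)$, set
$$w^0_k(U)=\frac{\ell^{4-d}}2\sum_p\langle\mathsf F^0_p,\mathsf F^0_p\rangle,\qquad\mathsf F^y=\dd\HH_\ell A^y(U),$$
where $p$ runs over the plaquettes based in $\{0,\ldots,\ell-1\}^d$. By (\ref{eq:loop}), this is a local function on a fixed domain $\D_{\delta_0}$, with $\|w_k^0\|_a\le C_a$ for every $a$.

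\subsection{Coordinates}

Gauge transformations which are trivial on $L\Z^d$ do not change $\B U$. We use them to make $U$ trivial on the trees formed by the paths $\gamma_x$; the other links keep their Haar distribution. Write the remaining links inside a block as $U_e=\exp a_e$. Write the links from block $y$ to block $y'=y+e_i$ as $U_e=(\exp a_e)V'_{yy'}$, with $a_e=0$ for one distinguished link. The variables $a_e$ which start in block $y$ form a vector $a_y$ in a direct sum $\h$ of copies of $\g$. To first order in $U=e^A$, each $a_e$ is the sum $a_e(A)$ of $A$ round a loop of length $O(L)$.

The link $V_{yy'}=(\B U)_{yy'}$ depends only on $V'_{yy'}$, $a_y$ and $a_{y'}$, and it equals $V'_{yy'}$ when $a=0$. So, for $\sup|a_y|<c_L$, the map $V'_{yy'}\mapsto V_{yy'}$ is a diffeomorphism of $G$. We obtain coordinates
$$U=\Psi_0(V,a),\qquad\B U=V,\qquad dU=\prod_yj_y(V,a)\;dV\,da,\qquad j_y(V,0)=1.$$
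The maps $\Psi_0$ and $j_y$ are gauge-covariant, real-analytic and of finite range. They extend holomorphically to $V\in\D_{c_L}$ and complex $|a|<c_L$. Near $a=0$, the Lipschitz constant of $\Psi_0$ in $a$ is at most $L^C$. Set
$$\Psi(V,\zeta)=\Psi_0(V,\bar a(V)+\zeta),\qquad\bar a_y(V)=a_y(\M A^y(V)).$$
Let $\psi B$ be the function with zero block means such that $\M B-\dd\psi B$ vanishes on the trees. Its kernel is bounded by $Ce^{-cr}$ at a distance of $r$ blocks. In the tree gauge the linearization of $\B$ is $\Q_L$. Therefore, to first order in $(B,\zeta)$,
\begin{equation}\label{eq:lin}
\log\Psi(e^B,\zeta)=\M B-\dd\psi B+\mathsf E\zeta,
\end{equation}
where $\mathsf E$ has finite range, $\Q_L\mathsf E\zeta=0$ and $a(\mathsf E\zeta)=\zeta$.

\begin{lemma}\label{lem:comp}
Let $L$ be large, $\delta$ small, and $\rho=c_L\delta$ with $c_L$ small. Let $v$ be a local function on $\D_\delta$ with $v(1)=0$, and let $x$ belong to block $0$. The function $v(\tau_x\Psi(V,\zeta))$ is defined for real $V\in\D_\delta$ and real $\zeta$ with $\sup|\zeta_y|<2\rho$. It extends to a local function $v^x$ of complex $V$ and $\zeta$ in the same range. If $1\le b\le\frac12\sqrt L$, then
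$$\|v^x\|_b\le C_bL^C\|v\|_1,\qquad|v^x(V,0)|\le CL^{-4}\big(\delta^2|\mu(v)|+L^{-1/4}\|v\|_1\big).$$
\end{lemma}

\pf $\bullet$ {\it The extension.} The imaginary part of $\Psi$ is concentrated between the blocks, and we spread it out by a complex gauge transformation. Write $V=e^{iY}V'$ with $V'$ real. Let $Y^y$ be the cochain $Y$ transported to $y$ by $V'$ along axial paths. On block $y$ set $g=\exp(-i\psi Y^y)$, and put $\hat\Psi=\Psi^g$. This field is covariant under real gauge transformations, and equals $\Psi$ when $V$ is real.

Put $V'$ in the axial gauge at a site, say $0$. On $\Lambda_{\log^2\delta}$ we then have $V=e^B$, with $|B_e|\le C\delta(1+|e|)$ and $\mathrm{Im}\,B=Y+o(\delta)$. Extend $B$ by zero. Use (\ref{eq:loop}), (\ref{eq:lin}) and the exponential decay of the kernels, and apply the real gauge transformation $\exp(-\psi\,\mathrm{Re}\,B)$. On block $0$ and its neighbours, we find
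\begin{equation}\label{eq:hat}
\hat\Psi=\exp\big(\M B+O_L(\sup|\zeta_y|)+o(\delta)\big),\qquad|\M B|\le C\delta/L.
\end{equation}
The conditions which define $\D_{\delta/2}$ are local and invariant under real gauge transformations. Hence $\hat\Psi\in\D_{\delta/2}$, and we set $v^x=v(\tau_x\hat\Psi)$. Near a given $V_0$, we may replace $g(V)$ by $g(V_0)$ without changing this value. So $v^x$ is holomorphic.

$\bullet$ {\it Locality.} Suppose that two pairs $(V,\zeta)$ agree on $\Lambda_r$, with $r\ge4$. The corresponding fields $\hat\Psi$ differ by at most $L^C\delta e^{-cr}$ on $x+\Lambda_{Lr/4}$. Replace the first by the second on this box. Cauchy's estimate controls the effect of this replacement, and the locality of $v$ controls the rest. The two values of $v^x$ thus differ by at most $\|v\|_1(L^Ce^{-cr}+Ce^{-\sqrt{Lr}/2})$. If $r$ is too small for Cauchy's estimate to apply, this bound is trivial. The first inequality follows.

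$\bullet$ {\it Size.} Let $\zeta=0$ and $r=\lceil\log^3L\rceil$. In the gauge (\ref{eq:hat}), replace $\hat\Psi$ by $1$ outside $x+\Lambda_r$. Apply $\exp(t\chi)$, $0\le t\le1$, where $\chi$ is the sum of $\M B$ along the axial paths from $x$ in this box, and is zero outside. Since $|\chi|\le Cr\delta/L$, we stay in $\D_\delta$. Truncate once more. The two truncations cost at most $L^{-10}\|v\|_1$. By the H\"older bound on $\dd\M B$, the resulting field is $e^A$, where, on the box and with $x$ as origin,
$$A=A^\Phi+O(r^2\delta L^{-5/2}),\qquad|\Phi|\le C\delta L^{-2}.$$
Taylor's formula gives $v(e^A)=\mu(v)(\Phi)+O(r^3L^{-9/2}\|v\|_1)$, whence the second inequality. \qed

Define $\LL v=L^{4-d}\sum_xv^x(\cdot,0)$, the sum being over block $0$. By (\ref{eq:semi}) and (\ref{eq:lin}), $\mu(\LL v)=\mu(v)$. Suppose that
\begin{equation}\label{eq:hyp}
\|v\|_1\le\eta\delta^2,\qquad|\mu(v)|\le L^{-1/4}\eta.
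\end{equation}
Then (\ref{eq:interp}) gives $\|\LL v\|_1\le C_bL^{-1/4+C/b}\eta\delta^2$. We fix $b\ge32$ so that this exponent is negative. For every large $L$, we conclude that
\begin{equation}\label{eq:contract}
\|\LL v\|_1\le\tfrac14\eta\delta^2.
\end{equation}

For $w^0_k$ we can say more. For some $\delta_1=\delta_1(L)$, the map $\Psi$ itself sends $\D_{\delta_1}\times\{\sup|\zeta_y|<\delta_1\}$ into $\D_{\delta_0/2}$. On this fixed domain, the locality argument above bounds every norm $\|w_k^0\circ\tau_x\Psi\|_a$ by $C_{L,a}$. By (\ref{eq:semi}), the difference $\LL w^0_k-w^0_{k+1}$ vanishes to third order at $1$. So its marginal part is zero and, by Lemma \ref{lem:vanish} and (\ref{eq:interp}), on $\D_\delta$,
\begin{equation}\label{eq:ref}
\|\LL w_k^0-w_{k+1}^0\|_1\le C_L\delta^{5/2}.
\end{equation}

\subsection{The fluctuation integral}

\begin{proposition}\label{prop:step}
Let $w_k=w_k^0+v$, where $v$ is a local function on $\D_\delta$ with $v(1)=0$ and $\|v\|_1\le\eta\delta^2$. Let $\beta$ be large. There is a local function $u$ on $\D_\delta$, with
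$$\|u\|_1\le C_L\eta^{3/2}\delta^2,\qquad|\mu(u)|\le C_\delta/\beta,$$
such that, for large $n'$ and $V\in\U_{n'}(\delta)$,
$$-\frac1\beta\log\int_{\max|\zeta_y|\le\rho/2}e^{-\beta W_k(\Psi(V,\zeta))}\prod_yj_y\;d\zeta=\mathsf c+W_k(\Psi(V,0))+\sum_yu(\tau_yV)+\eps.$$
Here $y$ runs over the torus of side $n'$, the constant $\mathsf c$ depends neither on $V$ nor on $z$, and $|\eps|\le C_\delta\big(\beta n'^{2d}e^{-c_\delta\beta}+n'^de^{-\sqrt{n'/3}}\big)$.
\end{proposition}

\pf We work on $\Z^d$ until the last step.

$\bullet$ {\it The gradient.} Set
$$\phi_0(V,\zeta)=\sum_{x\in\text{block }0}w_k^x(V,\zeta)-\beta^{-1}\log j_0(V,\bar a(V)+\zeta).$$
Let $\phi_y$ be its translates, and put $\J_y=\sum_{y'}\nabla_{\zeta_y}\phi_{y'}$. For any function in place of $\phi_0$, Cauchy's estimate gives $\|\J_0\|_{a/2}\le C_{L,a}\rho^{-1}\|\phi_0\|_a$ on $\sup|\zeta_y|<\rho$. To check the locality at distance $r$, treat the terms $|y'|\le r/2$ and $|y'|>r/2$ separately. By Lemma \ref{lem:comp}, the contributions of $v$ and $j_0$ to $\|\J_0\|_{16}$ are at most $C_L\eta\delta$.

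By (\ref{eq:semi}) and (\ref{eq:lin}), the contribution of $w_k^0$ to $\J$ has as its linear part the $\zeta$-gradient of
$$\tfrac12\ell^{4-d}\big\|\dd\HH_{\ell L}B+\dd\HH_\ell\mathsf E\zeta\big\|_2^2.$$
The cross term vanishes by Proposition \ref{prop:linear}, because $\Q_{\ell L}\dd\HH_\ell\mathsf E\zeta=0$. So this linear part is $H\zeta$, where $H$ is a symmetric, translation-invariant kernel bounded by $C_Le^{-c|y-y'|}$. By (\ref{eq:jensen}) and the identity $\zeta=a(\mathsf E\zeta)$,
$$\langle\zeta,H\zeta\rangle\ge\|\dd\mathsf E\zeta\|_2^2\ge c_L\|\zeta\|_2^2.$$
For a kernel such as $H$, let $H(V)$ be obtained by multiplying $H(y,y')$ by the adjoint holonomy of $V$ along the axial path from $y$ to $y'$. Write $\J=H(V)\zeta+\N(V,\zeta)$. The contribution of $w_k^0$ to $\N$ is defined on a domain independent of $\delta$, and vanishes to second order. By Lemma \ref{lem:vanish} and (\ref{eq:interp}), its norm is $O_L(\delta^{3/2})$. Hence
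\begin{equation}\label{eq:N}
\|\N_0\|_{16}\le C_L\eta\delta,\qquad|\nabla_{\zeta_y}\N_0|\le C_L\eta\,e^{-16\sqrt{|y|}}\quad\text{for }\sup|\zeta|\le\rho/2.
\end{equation}

$\bullet$ {\it The linear dynamics.} For $0\le s\le1$, put $H_s=1-s+sH$. The Fourier transform of $H_s$ is bounded and holomorphic in a strip, and its Hermitian part is at least $c_L$ in a thinner strip. So the kernel of $e^{-tH_s}$ is at most $e^{-c_Lt-3\kappa|y-y'|}$, for some small $\kappa=\kappa(L)>0$. We measure kernels $X$ in the submultiplicative norm
$$[X]=\sup_y\sum_{y'}e^{\kappa|y-y'|}|X(y,y')|.$$
Fix $t_0$ such that $[(e^{-t_0H_s})(V)]\le\frac14$ for all small $\delta$. By (\ref{eq:loop}), $[H_s(V)^j-(H_s^j)(V)]$ tends to $0$ with $\delta$ for each $j$, and it is at most $C_L^j$. Summing the exponential series, we get $[e^{-t_0H_s(V)}]\le\frac12$ for small $\delta$. Therefore
\begin{equation}\label{eq:decay}
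[e^{-tH_s(V)}]\le C_Le^{-c_Lt},\qquad t\ge0,\quad V\in\D_\delta.
\end{equation}

$\bullet$ {\it The nonlinear dynamics.} Let $\xi:\R\times\Z^d\to\h_{\mathbb C}$ be measurable, with $\sup|\xi|<\rho'$, where $\rho'/\delta$ is a small constant depending on $L$. Consider the equation
\begin{equation}\label{eq:fix}
\zeta(t)=\xi(t)+s\int_{-\infty}^te^{-(t-t')H_s(V)}\big((1-H(V))\xi(t')-\N(V,\zeta(t'))\big)\,dt'.
\end{equation}
By (\ref{eq:N}) and (\ref{eq:decay}), for small $\eta$ the right-hand side is a contraction of the ball $\sup|\zeta|\le\rho/4$. Its fixed point $\zeta^s(V,\xi)$ is holomorphic and gauge-covariant, and $|\zeta^s(V,0)|\le C_L\eta\delta$.

This solution is local in space and time. Indeed, suppose that two pairs $(V,\xi)$ agree on $[-r,r]\times\Lambda_r$. Put $\varpi(t,y)=\exp(-8\sqrt{(r-|t|\vee|y|)_+})$. Let $\Omega<\infty$ be the least constant such that the two solutions differ by at most $\Omega\varpi$. Subtract the two equations
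$$(\partial_t+H_s(V))(\zeta-\xi)=s(1-H(V))\xi-s\N(V,\zeta).$$
By (\ref{eq:N}) and the subadditivity of the square root, the source in the resulting equation is at most $C_L(\delta+\eta\Omega)\varpi$. By (\ref{eq:decay}), $\Omega\le C_L(\delta+\eta\Omega)$, so that $\Omega\le C_L\delta$.

Now define, with $\zeta^s$ evaluated at time $0$,
$$\Gamma(V,\xi)=\int_0^1\!\!\int_0^1\big\langle\zeta^s_0,\ \J_0(V,\sigma\zeta^s)-\sigma\zeta^s_0\big\rangle\,d\sigma\,ds.$$
Then $\|\Gamma\|_4\le C_L\delta^2$, locality being understood in space and time, and $|\Gamma(V,0)|\le C_L\eta^2\delta^2$. By (\ref{eq:interp}), $\|\Gamma(\cdot,0)\|_1\le C_L\eta^{3/2}\delta^2$.

$\bullet$ {\it The function $u$.} Let $(\xi_y)$ be independent stationary solutions in $\h$ of $d\xi=-\xi\,dt+\sqrt{2/\beta}\,d\mathsf B$, where $\mathsf B$ is a Brownian motion. Let $\bar\xi_y(t)$ be the nearest point to $\xi_y(t)$ in the ball of radius $\rho'/2$. Set
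$$u(V)=\EE\,\Gamma(V,\bar\xi)-\beta^{-1}\log j_0(V,\bar a(V)).$$
This is gauge-invariant, because the law of $\bar\xi$ is. We claim that
\begin{equation}\label{eq:oneloop}
\|u-\Gamma(\cdot,0)\|_1\le C_\delta/\beta.
\end{equation}
The term with $j_0$ satisfies this bound. As the law of $\bar\xi$ is symmetric, we may replace $\Gamma(V,\xi)-\Gamma(V,0)$ by its even part, which vanishes to second order in $\xi$. Write it as a telescoping sum over the truncations of $\xi$ to the boxes $[-r,r]\times\Lambda_r$. By Schwarz's lemma, the $r$-th term is at most $C_Le^{-4\sqrt r}$ times the supremum of $|\xi|^2$ on the next box. This supremum has mean at most $C_L(1+r)^{d+1}/\beta$. For the difference of two fields $V$ which agree on $\Lambda_R$, the same argument applies with $e^{-4\sqrt{r\vee R}}$ in place of $e^{-4\sqrt r}$. Summing over $r$ proves (\ref{eq:oneloop}), and with it the bound on $\|u\|_1$.

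$\bullet$ {\it The marginal part.} By (\ref{eq:oneloop}), it is enough to estimate $\mu(\Gamma(\cdot,0))$. For $\xi=0$, the solution is constant in time and satisfies $(1-s)\zeta^s+s\J(V,\zeta^s)=0$. At $V=1$ it is an invariant vector, hence zero. Let $\dot\zeta$ be its derivative at $V=1$ in the direction $A^\Phi$, with $|\Phi|\le1$. By gauge covariance the derivative vanishes on coboundaries, so $\dot\zeta_y$ does not depend on $y$. It satisfies $(H_s+s\nabla_\zeta\N)\dot\zeta=-s\dot\J$, where $\dot\J$ is the derivative of $\J(\cdot,0)$ in the same direction.

The action $w_k$ does not contribute to $\dot\J$. Its contribution has the form $\sum_xw_k^{(2)}(\tau_xA,\tau_xA')$, where $A=\M A^\Phi$ and $A'$ has finite support. By (\ref{eq:semi}), $\dd A$ is constant, so this equals $w_k^{(2)}(A,\sum_x\tau_xA')$. The second argument is a constant cochain, hence a coboundary, and the sum is zero. Only the term $\beta^{-1}\log j_0$ remains. Thus $|\dot\zeta|\le C_\delta/\beta$, by (\ref{eq:N}) and (\ref{eq:decay}). Since $\mu(\Gamma(\cdot,0))(\Phi)$ is an average of products of $\dot\zeta_0$ with bounded vectors, we obtain $|\mu(u)|\le C_\delta/\beta$.

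$\bullet$ {\it The integral.} Let $V\in\U_{n'}(\delta)$. Central gauge transformations act trivially on $\h$, so $\J(V,\cdot)$ maps periodic $\zeta$ to periodic $\zeta$. On the convex set $\{\max|\zeta_y|\le\rho/2\}$ of real periodic $\zeta$, put
$$\mathcal W_s(\zeta)=\frac{1-s}2\sum_y|\zeta_y|^2+s\sum_y\big(\phi_y(V,\zeta)-\phi_y(V,0)\big).$$
Let $\nu_s$ be the probability measure on this set proportional to $e^{-\beta\mathcal W_s}$. Then
\begin{equation}\label{eq:ds}
-\frac1\beta\frac d{ds}\log\int e^{-\beta\mathcal W_s}d\zeta=\sum_y\int\!\!\int_0^1\langle\zeta_y,\J_y(V,\sigma\zeta)-\sigma\zeta_y\rangle\,d\sigma\,d\nu_s(\zeta).
\end{equation}
The Hessian of $\mathcal W_s$ is the symmetric matrix $H_s(V)+s\nabla_\zeta\N$. By (\ref{eq:N}) and (\ref{eq:decay}), its semigroup decays exponentially in the supremum norm. So its eigenvalues are at least $c_L$.

The Langevin equation $d\zeta=-\nabla\mathcal W_s\,dt+\sqrt{2/\beta}\,d\mathsf B$, normally reflected in our convex set \cite{Tan}, has $\nu_s$ as its invariant measure. Start it from $\nu_s$ at time $-\beta$. Compare it with $\zeta^s(V,\bar\xi)$, where $\xi$ is now periodic and driven by the same $\mathsf B$. Outside an event of probability $C_\delta\beta n'^de^{-c_\delta\beta}$, we have $\bar\xi=\xi$ during $[-\beta,0]$. Then, by (\ref{eq:fix}), $\zeta^s$ solves the same equation during this interval, without touching the boundary. By convexity, the Euclidean distance between the two solutions contracts by a factor $e^{-c_L\beta}$. In (\ref{eq:ds}) we may therefore replace $\nu_s$ by the law of $\zeta^s(0)$, with an error at most $C_\delta\beta n'^{2d}e^{-c_\delta\beta}$.

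Finally, on $y+\Lambda_{n'/3}$ the periodic noise has the same law as the noise on $\Z^d$. Exchanging them in the $y$-th term costs at most $C_\delta e^{-\sqrt{n'/3}}$. Integrating (\ref{eq:ds}) over $s$ gives the result. \qed

\subsection{Proof of Proposition \ref{prop:eff}}

Let $w_0$ be the sum of $\mathrm{tr}(1-\frac12(U_p+U_p^{-1}))$ over the plaquettes based at $0$. Then $v_0=w_0-w_0^0$ vanishes to third order, so it satisfies (\ref{eq:hyp}) for small $\delta$, and $\mu(v_0)=0$. Suppose that $v_k=w_k-w_k^0$ satisfies (\ref{eq:hyp}). Take $u$ from Proposition \ref{prop:step}, with $\beta=\beta_k$, and set
$$w_{k+1}=\LL w_k+L^{4-d}(u-u(1)).$$
By (\ref{eq:contract}) and (\ref{eq:ref}),
$$\|v_{k+1}\|_1\le\tfrac14\eta\delta^2+C_L\delta^{5/2}+C_L\eta^{3/2}\delta^2\le\eta\delta^2,\qquad|\mu(v_{k+1})-\mu(v_k)|\le C_\delta/\beta_k.$$
Since $\sum\beta_k^{-1}\to0$, condition (\ref{eq:hyp}) holds for every $k\le K$.

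1. If $U\in\U_{n_k}(\theta)$, then its coordinates satisfy $V\in\U_{n_{k+1}}(C_L\theta)$ and $|\zeta_y|\le C_L\theta$. We choose $\theta$ with $C_L\theta\le\rho/2$. Conversely, if $V\in\U_{n_{k+1}}(\delta)$ and $|\zeta_y|\le\rho/2$, then $\Psi(V,\zeta)\in\U_{n_k}(\delta)$. As $\beta_k=L^{4-d}\beta_{k+1}$, both inequalities follow from Proposition \ref{prop:step} and (\ref{eq:adm}).

2. This follows from the bounds on the norms and from Cauchy's estimate.

3. Lemma \ref{lem:vanish} gives $|w_k^0|\le CE_0^*$ and $|v_k|\le C\eta E_0^*$. For a plaquette $P$ based at $y$, apply (\ref{eq:jensen}) to $\mathsf F^y$. On the left, replace $|\dd A^y(U)_P|^2$ by $|U_P-1|^2$. On the right, replace $\mathsf F^y_p$ by $\mathsf F^{y'}_p$, where $p$ is based in $\ell y'+\{0,\ldots,\ell-1\}^d$. Each side changes by a local function on $\D_{\delta_0}$ which vanishes to third order, hence by at most $C\delta E_y^*$. Sum over $P\in Y$, and take $\delta\le\eta$.

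4. Let $\Phi$ be the curvature of $\omega$ at $y/m$. Then $A^y(V_m^\omega)$ is the axial primitive of $m^{-2}\Phi$, up to an error $O(m^{-3}(1+r)^C)$ at distance $r$ from $y$. By Proposition \ref{prop:linear}, $w_K^0(\tau_yV^\omega_m)=\frac12m^{-4}|\Phi|^2+O(m^{-5})$. Sum over $y$ and add the bound on $v_K$. \qed

\section{The removal of large fields}\label{sec:repair}

This is where we use the topology of $G$. Since $G$ is a compact $2$-connected manifold, every $\lambda$-Lipschitz map from a subset of $\R^3$ to $G$ has a $C\lambda$-Lipschitz extension to $\R^3$, see \cite{LS}. We write $\nu=5-d$, and we take logarithms of minimal norm in $\g$. The fields in the next two subsections are arbitrary.

\subsection{On the boundary of a cube}

\begin{lemma}\label{lem:gauge}
There is an integer $q\ge4$ with the following property. Let $\Sigma$ be the boundary of a lattice cube of side $R=q^J$. For $0\le j\le J$, let $\Sigma_j$ be its subdivision into cells of side $Rq^{-j}$. Let $f_j$ be the sum of $|U(\partial P)-1|^2$ over the squares $P$ of $\Sigma_j$. Suppose that $f_j\le(1+j)^2q^{-\nu j}\En$ for all $j$. Then there is a gauge transformation $g$ such that
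$$R^\nu\sum_{e\subset\Sigma}|U_e^g-1|^4\le C(\En+\En^{6/5}).$$
\end{lemma}

\pf We define $g$ successively on the vertices of $\Sigma_0,\Sigma_1,\ldots$ For an edge $e$ of $\Sigma_j$, let $A_e=\log U^g(e)$. Define $a_j$ by $a_j^4=\sum_\sigma\sum_{e\subset\sigma}|A_e|^4$, where $\sigma$ runs over the $(d-1)$-cells of $\Sigma_j$. Let $b_j$ be the $\ell^4$ norm of the numbers $|U(\partial P)-1|$. These are bounded, so $b_j\le C\min(f_j^{1/2},f_j^{1/4})\le Cf_j^{3/10}$. Hence
\begin{equation}\label{eq:bj}
q^{\nu j/4}b_j\le C(1+j)\min\big(\En^{1/4},\ \En^{3/10}q^{-j/20}\big).
\end{equation}
An axial gauge gives $a_0\le Cb_0$.

We describe two ways to pass from $\Sigma_j$ to $\Sigma_{j+1}$. For a cell $\sigma$ of $\Sigma_j$ of any dimension, let $A_\sigma$ be the maximum of $|A_e|$ over its edges. Let $F_\sigma$ be the maximum of $|U(\partial P)-1|$ over the squares of $\Sigma_{j+1}$ which it contains. In an axial gauge on $\sigma$, the edges of $\Sigma_{j+1}$ have holonomy $1+O(qF_\sigma)$. Read in this gauge, $g$ becomes a $G$-valued function whose increments are the new holonomies, up to $O(qF_\sigma)$.

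The first way is to extend this function from $\partial\sigma$ to $\sigma$ by the Lipschitz extension theorem, in order of increasing dimension. The new edges in $\sigma$ then satisfy $|A_e|\le CA_\sigma/q+C_qF_\sigma$. This gives, with $C_0\ge1$ independent of $q$,
\begin{equation}\label{eq:R1}
a_{j+1}\le C_0q^{-\nu/4}a_j+C_qb_{j+1}.
\end{equation}

For the second way, normalize the function to be $1$ at a corner of $\sigma$. In the interior of $\sigma$, define its logarithm by multilinear interpolation from the corners. On a face of $\sigma$, this formula agrees with the one used for that face up to $O_q(A_\sigma^2+F_\sigma)$. Up to the same error, each new $A_e$ is therefore $1/q$ times a convex combination of the old values on the parallel edges of $\sigma$. These estimates are trivial unless $A_\sigma$ and $F_\sigma$ are small. By symmetry, each old edge of a $(d-1)$-cell has total weight $q^{d-1}$ in these combinations. Jensen's inequality gives
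\begin{equation}\label{eq:R2}
a_{j+1}\le q^{-\nu/4}a_j+C_q(a_j^2+b_{j+1}).
\end{equation}

At each step we keep the better extension, so that both inequalities hold. Fix $q\ge(2C_0)^{24}$ and put $\alpha_j=q^{\nu j/4}a_j$. By (\ref{eq:bj}) and (\ref{eq:R1}), $\alpha_j\le C\En^{1/4}q^{\nu j/24}$. Let $j_0$ be the first $j\ge0$ such that $q^{\nu j}\ge\En^{6/5}$. Then $\alpha_j\le C(\En^{1/4}+\En^{3/10})$ for $j\le j_0$, and $\sum_{j\ge j_0}a_j\le C$. For $j\ge j_0$, (\ref{eq:bj}) and (\ref{eq:R2}) give
$$\alpha_{j+1}\le(1+Ca_j)\alpha_j+C(1+j)q^{-j/20}\En^{3/10}.$$
Hence $\alpha_J\le C(\En^{1/4}+\En^{3/10})$. \qed

\subsection{Inside the cube}

If $\Box$ is a cube of side $R$, we denote by $\Box^+$ its $\sqrt R$-neighbourhood.

\begin{lemma}\label{lem:fill}
Let $R$ be a large power of $q$, and let $D=E_{\Lambda_R}(U)-E_{\Lambda_{R/q}}(U)$. There are a cube $\Box\supset\Lambda_{R/q}$ of side $R$ and a field $U'$, equal to $U$ except on the links interior to $\Box$, such that $E_{\Box^+}(U')\le C(D^{1/2}+D^{9/10})$.
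\end{lemma}

\pf Choose the lowest corner of $\Box$ uniformly among the sites of $[-2R/3,-R/3]^d$, and let $\Sigma=\partial\Box$. For a square $P$ of side $r=Rq^{-j}$, we have $|U(\partial P)-1|^2\le r^2E_P(U)$. A given plaquette lies in a square of $\Sigma_j$ with probability at most $CR^{-1}r^{3-d}$, and only the plaquettes counted in $D$ can do so. Thus $\EE f_j\le Cq^{-\nu j}R^{4-d}D$. Likewise, the mean energy of $\Box^+\setminus\Box$ is at most $CR^{-1/2}D$. By Markov's inequality, there is a choice of $\Box$ for which the hypothesis of Lemma \ref{lem:gauge} holds with $\En=CR^{4-d}D$, and moreover
$$E_\Sigma(U)\le R^{-\nu}\En,\qquad E_{\Box^+\setminus\Box}(U)\le CR^{-1/2}D\le CD^{7/8}.$$
The last inequality uses $D\le CR^4$.

We work in the gauge of Lemma \ref{lem:gauge}. Define $\alpha$ by $\alpha^4=\En+R^\nu\sum_{e\subset\Sigma}|U_e-1|^4$. Then $\alpha\le CR$, so we can choose an integer $t\in[1,R/4]$ comparable to $R/(1+\alpha)$. Project the sites of $\Box$ within distance $t+1$ of $\Sigma$ radially onto $\Sigma$, and round to a nearest site. For a link $e$ of this shell, let $\tilde A_e$ be the logarithm of the holonomy of $U$ along a shortest path in $\Sigma$ between the images of its endpoints. Set
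$$U'_e=\exp\big((1-\mathrm{dist}(e,\Sigma)/t)_+\,\tilde A_e\big)$$
in the shell, and $U'_e=1$ further inside. This agrees with $U$ on $\Sigma$.

The image of a plaquette $p$ of the shell is a loop of bounded length in $\Sigma$. Hence $|U_p'-1|\le C(F+a/t+a^2)$, where $F$ and $a$ are the maxima of $|U_{p'}-1|$ and $|U_e-1|$ on $\Sigma$ within a bounded distance of this loop. Each site of $\Sigma$ has $O(t)$ preimages. By the Cauchy-Schwarz inequality, $\sum_{e\subset\Sigma}|U_e-1|^2\le CR^{d-3}\alpha^2$. Therefore
$$E_\Box(U')\le C\big(tR^{d-5}\alpha^4+t^{-1}R^{d-3}\alpha^2\big)\le CR^{d-4}(\alpha^2+\alpha^3).$$
By Lemma \ref{lem:gauge}, this is at most $CR^{d-4}(\En^{1/2}+\En^{9/10})$. Since $d\le4$, the result follows. \qed

\begin{corollary}\label{cor:move}
Given $\theta,\eta,R_0>0$, there exists $R_1$ such that the following holds. If $|U_p-1|\ge\theta/2$, then there is a cube $\Box\supset p$, of side between $R_0$ and $R_1$, inside which $U$ can be changed into a field $U'$ with $E_{\Box^+}(U')<\eta E_{\Box^+}(U)$.
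\end{corollary}

\pf Put $p$ at the origin and let $E_J=E_{\Lambda_{q^J}}(U)\ge\theta^2/4$. If the field of Lemma \ref{lem:fill} is not suitable for $R=q^J$, then $D=E_J-E_{J-1}$ satisfies $C(D^{1/2}+D^{9/10})\ge\eta E_{J-1}$. As long as this happens, $E_J$ grows by at least a fixed amount at each step. Once it is large, it satisfies $E_J\ge c_\eta E_{J-1}^{10/9}$. This doubly exponential growth contradicts $E_J\le Cq^{dJ}$ after a number of steps which depends only on $\theta$, $\eta$ and $R_0$. \qed

\subsection{Proof of Proposition \ref{prop:repair}}

Apply Corollary \ref{cor:move} repeatedly on the torus, as long as some plaquette satisfies $|U_p-1|\ge\theta/2$. The moves can be chosen measurably, from a countable dense family. Each lowers $E$ by at least $\theta^2/8$. So we stop after a finite number $N=N(U)$ of moves, in cubes $\Box_1,\ldots,\Box_N$, at a field $U'\in\U_{n_k}(\theta/2)$.

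Let $Y$ and $Y^+$ be the sets of plaquettes contained in some $\Box_i$ and in some $\Box_i^+$, respectively. Put $\Delta=E(U)-E(U')\ge N\theta^2/8$. Count each plaquette of $Y^+$ at the last move whose enlarged cube contains it. The energy left in $\Box_i^+$ by the $i$-th move is at most $2\eta$ times the energy which that move removes. Hence
$$E_{Y^+}(U')\le2\eta\Delta,\qquad\Delta\le E_Y(U)\le E_{Y^+}(U)\le2\Delta.$$

Let us show that the effective action has decreased too. For $k=0$, it has decreased by $\Delta/2$. For $k\ge1$, both $U$ and $U'$ belong to its domain, and the intermediate fields play no role. Let $X$ be the set of sites which lie within $\frac12\sqrt R$ of some $\Box_i$, where $R$ is the side of $\Box_i$. Let $\eps$ denote a quantity which tends to $0$ as $R_0\to\infty$. By Proposition \ref{prop:eff}.2, the sites outside $X$ contribute at most $\eps N$ to $|W_k(U)-W_k(U')|$. Moreover, $\sum_{x\in X}E_x^*\le CE_{Y^+}+\eps N$. So Proposition \ref{prop:eff}.3 gives
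$$W_k(U)-W_k(U')\ge\tfrac12E_Y(U)-C\eta E_{Y^+}(U)-CE_{Y^+}(U')-\eps N.$$
For $\eta$ small and $R_0$ large, this is at least $\Delta/4\ge3\gamma N$, where $\gamma=\theta^2/96$.

Define $\PP U$ by multiplying each link of $U'$ in $\bigcup_i\Box_i$ by an independent element of $G$, uniform in a small ball about $1$. There are at most $CR_1^dN$ such links. We choose the radius, independently of $U$ and $k$, so that $\PP U\in\U_{n_k}(\theta)$ and $W_k(\PP U)\le W_k(U)-2\gamma N$. This is possible by Proposition \ref{prop:eff}.2.

Now fix $N$ and the cubes. The fields $U$ and $\PP U$ agree outside the cubes. Inside them, given $U$, the law of $\PP U$ has density at most $C_\delta^N$ with respect to Haar measure. So the image under $\PP$ of the corresponding part of $e^{\gamma\beta_kN}\lambda_k$ is at most $(C_\delta e^{-\gamma\beta_k})^N\lambda_k$. There are at most $(R_1n_k^d)^N$ choices of cubes, and we conclude by summing over $N\ge0$. \qed

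\section*{Appendix: A proof of Proposition \ref{prop:linear}}

We obtain the decay by a hole-filling argument, as in \cite{MP}. Write $\Q=\Q_\ell$.

We begin on $\Z$. For a function $f$, let $\I f$ be the piecewise linear interpolation of $f$ between the points of $\ell\Z$, corrected in each block by a multiple of a tent function so that $\Q\I f=f$. The operators $\dd\I$ and $1-\I\Q$ have finite range and annihilate the constants. They can therefore be written $\dd\I=\I\dd$ and $1-\I\Q=\hh\dd$, which defines $\I$ and $\hh$ on $1$-cochains. Their kernels have range $O(\ell)$, and are $O(1/\ell)$ and $O(1)$ respectively. Every $1$-cochain on $\Z$ is a coboundary, so in both degrees
\begin{equation}\label{eq:homotopy}
\Q\I=1,\qquad\dd\I=\I\dd,\qquad\Q\hh=0,\qquad1-\I\Q=\dd\hh+\hh\dd.
\end{equation}
On $\Z^d$, the operator $\Q$ is a tensor power. Take for $\I$ the tensor power, and for $\hh$ the sum $\sum_i(\I\Q)^{\otimes(i-1)}\otimes\hh\otimes1^{\otimes(d-i)}$ with the usual signs. Then (\ref{eq:homotopy}) still holds. On square-summable cochains and on bounded cochains, $\I\Q$ and $\hh/\ell$ are bounded uniformly in $\ell$.

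Let $F$ be a closed $2$-cochain. Let $\chi$ be a cut-off function with gradient $O(1/\ell)$, which varies only in a cubical shell of thickness $\ell$. Suppose that $\Q F=0$ within distance $C\ell$ of the support of $\chi$. The cochain
$$F'=\dd\hh(\chi F)=\chi F-\I\Q(\chi F)-\hh\dd(\chi F)$$
is closed and satisfies $\Q F'=0$. Its last two terms are supported in a shell $\mathsf S$ of thickness $C\ell$, and their $2$-norms are at most $C$ times that of $F$ on $\mathsf S$. So, if $F$ is orthogonal to $F'$,
\begin{equation}\label{eq:hole}
\sum\chi|F|^2\le C\sum_{\mathsf S}|F|^2.
\end{equation}

Apply this to the difference of two cochains as in part 1, with $\chi$ of finite support. Its squared norm on $\Lambda_r$ grows by a fixed factor whenever $r$ increases by $C\ell$. As it has polynomial growth, it is zero. This proves uniqueness. By (\ref{eq:homotopy}), each test cochain $F'$ in part 1 equals $\dd\hh F'$, so it is orthogonal to the constants. This proves the assertion about constant $\dd B$.

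Let now $B$ be the indicator of a link at the origin. Subtract from $\dd\I B$ its orthogonal projection on the space of closed square-summable $F'$ with $\Q F'=0$, and call the result $F$. Then $F$ is closed, $\Q F=\dd B$ and $\|F\|_2\le C\ell^{d/2-2}$. Use (\ref{eq:hole}) with $\chi$ vanishing near the origin and equal to $1$ near infinity. It shows that the squared norm of $F$ outside $\Lambda_r$ decays like $e^{-cr/\ell}$. In particular, the mean of $|F|$ within distance $C\ell$ of $x$ is at most $C\ell^{-2}e^{-c|x|/\ell}$.

If $A$ is the indicator of a link at $x$, then $\dd A-\I\dd\Q A$ is closed and is annihilated by $\Q$. So $\langle F,\dd A\rangle=\langle F,\I\dd\Q A\rangle$. The cochain $\I\dd\Q A$ is $O(\ell^{-1-d})$ and is supported within distance $C\ell$ of $x$. Hence $|\dd^*F(x)|\le C\ell^{-3}e^{-c|x|/\ell}$.

Since $F$ is closed, it solves $-\Delta F=\dd\dd^*F$. On a cube of side $6\ell$ centred at $x$, write $F$ as a harmonic function plus the potential of $\dd(\chi\,\dd^*F)$, where $\chi$ is now the indicator of a slightly larger cube. The first and second differences of the lattice Green function are $O(|x|^{1-d})$ and $O(|x|^{-d})$. Together with the interior estimates for discrete harmonic functions \cite[Chapters 4 and 6]{LL}, this gives the stated bounds on $F$ and its increments.

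Finally, set $\HH_\ell B=\I B+\hh F$. By (\ref{eq:homotopy}), $\dd\HH_\ell B=F$ and $\Q\HH_\ell B=B$. The bound on $\HH_\ell B$ follows from that on $F$. We extend $\HH_\ell$ to all $B$ of polynomial growth by translation and linearity. \qed

\end{document}
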